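\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The Chang--Yang problem on complex quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the sharp range of rigidity for the Monge--Amp\`ere mean field equation on the complex quadric $Q^n$, in every dimension. If $\omega$ is the symmetric metric, with $\Ric\omega=n\omega$, then $\Ric\omega'=\beta\omega'-(\beta-n)\omega$ forces $\omega'=\omega$ for $n<\beta\le n+1$, while other solutions exist for every $\beta\in(n+1,n+2)$. We also prove that the Moser--Trudinger inequality for K\"ahler potentials with center of mass at the origin holds with the optimal exponent $n+1$ and with no additive constant. It follows that the analytic polystability threshold of $Q^n$ is $(n+1)/n$. The inequality comes from a sharp automorphism-invariant inequality of Szeg\H{o} type. For $n=1$ we obtain a new proof of the theorem of Gui and Moradifam, which settled the Chang--Yang conjecture on $\mathbb S^2$.
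\end{abstract}

\maketitle

{\bf Key words}: Complex quadric, Monge--Amp\`ere mean field equation, Moser--Trudinger inequality, Chang--Yang conjecture, Szeg\H{o} inequality, K-energy
\vskip4mm

{\bf 2020 AMS subject classification}: 32Q20, 32W20, 35J96, 53C55

\section{Introduction}

Let $n\ge1$ and $N=n+2$. On the quadric
\[
Q=Q^n=\{[z]\in\PP^{n+1}: z\cdot z=z_1^2+\dots+z_N^2=0\}
\]
we study the equation
\begin{equation}\label{eq}
\MA(u)=\frac{e^{-\beta u}\sigma}{\int_Qe^{-\beta u}d\sigma},\qquad u\in\HH,
\end{equation}
with a parameter $\beta>0$. Here $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega=dd^c\log|z|^2$, and $\HH$ is the set of $u\in C^\infty(Q)$ with $\omega_u=\omega+dd^cu>0$. The measures $\MA(u)=\frac12\omega_u^n$ and $\sigma=\MA(0)$ have mass one. Since $\Ric\omega=n\omega$, equation \eqref{eq} says that
\[
\Ric\omega_u=\beta\omega_u-(\beta-n)\omega .
\]

The solutions are the critical points of $\log\int e^{-\beta u}d\sigma+\beta E(u)$, where $E$ is the Monge--Amp\`ere energy, defined by $dE=\MA$ and $E(0)=0$. We also use
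\[
(I-J)(u)=E(u)-\int_Qu\,\MA(u),\qquad \Ent(\mu)=\int_Q\log\frac{d\mu}{d\sigma}\,d\mu,
\]
and the K-energy $\mathcal M(u)=\Ent(\MA(u))-n(I-J)(u)$.

For $\beta=n$, \eqref{eq} is the K\"ahler--Einstein equation. Its solutions form one orbit of $\GG=SO(N,\C)$ \cite{BM}, and the inequalities
\begin{equation}\label{DT}
\log\int_Qe^{-nu}d\sigma\le-nE(u),\qquad \mathcal M(u)\ge0
\end{equation}
hold on $\HH$ \cite{BM,DT}. For $\beta<n$ the solution is unique up to a constant \cite{BM}. Uniqueness results for general Monge--Amp\`ere mean field equations, such as those in \cite{Ber13,LP}, likewise concern parameters up to the K\"ahler--Einstein value or small parameters. For $\beta>n$ the twisting form is negative and the usual convexity is lost.

One can improve \eqref{DT} by fixing the center of mass. To a positive measure $\nu$ on $Q$ we attach the Hermitian matrix
\[
G(\nu)_{ij}=\int_Q\frac{z_i\bar z_j}{|z|^2}\,d\nu .
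\]
Its imaginary part is the integral of the moment map of $SO(N)$. We call $\nu$ \emph{centered} if $G(\nu)$ is real. By the theorem of Darvas and Rubinstein \cite{DR}, there are $\epsilon>0$ and $C$ such that $\mathcal M\ge\epsilon(I-J)-C$ whenever $\MA(u)$ is centered. The theorem determines neither the best $\epsilon$ nor $C$.

The case $n=1$ is classical. Then $Q=\mathbb S^2$, and with $v=-\beta u/2$ and $\alpha=1/\beta$ equation \eqref{eq} becomes
\begin{equation}\label{S2}
-\alpha\Delta v+1-\frac{e^{2v}}{\int e^{2v}d\sigma}=0 .
\end{equation}
Aubin \cite{Au} showed that the corresponding functional is bounded below on centered functions when $\alpha>\frac12$. Chang and Yang \cite{CY} conjectured that its infimum is zero. After the work of Gui and Wei \cite{GW} on axially symmetric functions and of Ghoussoub and Lin \cite{GL} on $\alpha\ge\frac23$, Gui and Moradifam \cite{GM} proved that \eqref{S2} has only constant solutions for $\frac12\le\alpha<1$. Their tool, the sphere covering inequality, is two-dimensional.

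The problem has a conformal and a K\"ahler version in higher dimensions. The conformal one, for Beckner's inequality on real spheres, was recently solved in \cite{GLWY,GHLWXZ}. On the K\"ahler side, Andreasson, Berman and Svensson \cite{ABS} study the best coercivity constant, which they call the analytic polystability threshold $\delta^A_{\rm PS}$. They give its value for log Fano curves, and on $\PP^1$ they state the sharp inequality with $C=0$. We solve the K\"ahler version for all quadrics.

\begin{theorem}\label{main1}
If $n<\beta\le n+1$, then every solution of \eqref{eq} is constant.
\end{theorem}

\begin{theorem}\label{main2}
Let $u\in\HH$.
\begin{itemize}
\item[(a)] If $0<\beta\le n+1$ and $e^{-\beta u}\sigma$ is centered, then
\[
\log\int_Qe^{-\beta u}d\sigma\le-\beta E(u).
\]
\item[(b)] If $\MA(u)$ is centered, then $\Ent(\MA(u))\ge(n+1)(I-J)(u)$.
\end{itemize}
In both parts equality holds only for constant $u$. Both parts fail if $n+1$ is replaced by a larger number, even if an additive constant is allowed.
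\end{theorem}

Write $(I-J)^{\GG}$ for the infimum of $I-J$ over the $\GG$-orbit of $\omega_u$. In our normalization the threshold of \cite{ABS} is
\[
\delta^A_{\rm PS}(Q)=1+\sup\{\epsilon:\ \mathcal M-\epsilon n(I-J)^{\GG}\text{ is bounded below}\}.
\]

\begin{corollary}\label{cor}
We have $\mathcal M\ge(I-J)^{\GG}$ on $\HH$, and $\delta^A_{\rm PS}(Q^n)=(n+1)/n$.
\end{corollary}

Theorem \ref{main2} is deduced from an inequality of Szeg\H{o} type that needs no constraint. Invariant two-point inequalities on real spheres appear in \cite{CG,GHX}.

\begin{theorem}\label{Szego}
For all $u\in\HH$,
\[
(n+2)\iint_{Q\times Q}\frac{|z\cdot w|^2}{|z|^2|w|^2}\,e^{-(n+1)(u(z)+u(w))}\,d\sigma(z)\,d\sigma(w)\le e^{-2(n+1)E(u)} .
\]
Equality holds if and only if $\omega_u=A^*\omega$ for some $A\in\GG$.
\end{theorem}

The range in Theorem \ref{main1} cannot be extended. For $n=1$ the next result is known \cite{Lin}.

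\begin{theorem}\label{main3}
For every $\beta\in(n+1,n+2)$, equation \eqref{eq} has a nonconstant $O(n+1)$-invariant solution.
\end{theorem}

The closest method is Berman's \cite{Ber09}. Using Berndtsson's positivity theorem, he proved a sharp inequality for the determinant of $G(e^{-(n+1)u}\sigma)$; see \eqref{berman}. We need to bound the trace, and the determinant does not control it. We therefore give the eigenvalues different weights. The resulting functionals are still geodesically convex. Our main observation is that on a quadric each of them has an explicit critical point, the restriction of a Fubini--Study metric. This reduces the problem to properties of one convex function of $N$ real variables.

Section 2 contains the identities for these metrics. Theorems \ref{main2} and \ref{Szego} and Corollary \ref{cor} are proved in Section 3, Theorem \ref{main1} in Section 4, and Theorem \ref{main3} in Section 5. Section 6 comments on the scope of the method.

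\section{Preliminaries and Integral Identities}

Throughout the paper
\[
p=n+1=N-1,\qquad t_i=\frac{|z_i|^2}{|z|^2},\qquad \Gamma(u)=G(e^{-pu}\sigma).
\]
We use the standard facts that $E$ is concave on $\HH$ and that $I-J\ge J/n$, where $J(u)=\int u\,d\sigma-E(u)$. If $\nu$ is invariant under all sign changes $z_i\mapsto-z_i$, then $G(\nu)$ is diagonal. Also $G(\sigma)=\mathrm{Id}/N$.

Let $\{P=0\}\subset\PP^{n+1}$ be a smooth hypersurface. Let $\eta_P$ be the Poincar\'e residue of $P^{-1}\sum_i(-1)^iy_i\,dy_1\wedge\dots\widehat{dy_i}\dots\wedge dy_N$. On the hypersurface one has the classical formula
\begin{equation}\label{vol}
(dd^c\log|y|^2)^n=C_n\,\frac{|\nabla P|^2}{|y|^{2p}}\,|\eta_P|^2 .
\end{equation}
By unitary invariance it suffices to check it at $y=(1,0,\dots,0)$ with $\nabla P=(0,\dots,0,a)$. There $\eta_P=\pm a^{-1}dy_2\wedge\dots\wedge dy_{n+1}$.

For $P=z\cdot z$ we write $\eta=\eta_P$. It is a $\GG$-invariant trivialization of $K_Q\otimes\mathcal O(n)$, and $\sigma=C|z|^{-2n}|\eta|^2$. Thus the $z_i\eta$ form a basis of $H^0(Q,K_Q\otimes\mathcal O(p))$. Up to a constant, $\Gamma(u)$ is their $L^2$ Gram matrix for the weight $p(\log|z|^2+u)$.

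For $A\in\GG$ put
\[
(A\cdot u)(z)=u(Az)+\log\frac{|Az|^2}{|z|^2},
\]
so that $\omega_{A\cdot u}=A^*\omega_u$. The invariance of $\eta$ gives
\begin{equation}\label{action}
\Gamma(A\cdot u)=A^{-1}\Gamma(u)(A^{-1})^*,\qquad
\int e^{-\beta A\cdot u}d\sigma=\int\Big(\frac{|A^{-1}z|^2}{|z|^2}\Big)^{\beta-n}e^{-\beta u}d\sigma .
\end{equation}
Moreover $E(A\cdot u)=E(u)$. Indeed, the difference is independent of $u$, so it is a real character of the connected semisimple group $\GG$.

Let $\mathfrak p$ be the space of purely imaginary antisymmetric matrices; these are Hermitian. Every $A\in\GG$ is of the form $ke^B$ with $k\in SO(N)$ and $B\in\mathfrak p$. A Hermitian matrix $G$ is real if and only if $\tr(BG)=0$ for all $B\in\mathfrak p$. The next two lemmas are the usual arguments of Kempf--Ness and Kazdan--Warner.

\begin{lemma}\label{KN}
{\rm(i)} If $\mu$ is a centered volume form, then $\int\log(|Az|^2/|z|^2)\,d\mu\ge0$ for all $A\in\GG$. Equality holds only for $A\in SO(N)$.

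{\rm(ii)} For each $u\in\HH$ there are $A,A'\in\GG$ such that $\Gamma(A\cdot u)$ is diagonal and $\MA(A'\cdot u)$ is centered.
\end{lemma}

\begin{proof}
(i) Write $A=ke^B$. By Jensen's inequality,
\[
\log\frac{|Az|^2}{|z|^2}\ge\frac{2\langle Bz,z\rangle}{|z|^2},
\]
and the right side has integral $2\tr(BG(\mu))=0$. Equality forces every point of $Q$ to be an eigenvector of $B$, so $B=0$.

(ii) The functions $\tr(A\Gamma(u)A^*)$ and $\int\log(|Az|^2/|z|^2)\,\MA(u)$ are proper and bounded below on $\GG$. At a minimum $A$, differentiate along $e^{sB}A$ with $B\in\mathfrak p$. This shows that $\Gamma(A^{-1}\cdot u)$ is real in the first case, and that $\MA(A^{-1}\cdot u)$ is centered in the second. A real symmetric matrix is diagonalized by $SO(N)$.
\end{proof}

\begin{lemma}\label{KW}
If $u$ solves \eqref{eq} and $\beta\ne n$, then $\MA(u)$ is centered.
\end{lemma}

\begin{proof}
The derivative of $\log\int e^{-\beta u}d\sigma+\beta E(u)$ along $e^{sB}\cdot u$ vanishes at $s=0$. By \eqref{action} it equals $-2(\beta-n)\tr(BG(\MA(u)))$.
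\end{proof}

We now introduce the comparison metrics. For $x\in\R^N$ and $c_i=e^{x_i}$, let
\[
u_c=\log\sum_i\frac{t_i}{c_i}\in\HH .
\]
Let $\xi_1,\dots,\xi_N$ be independent standard real Gaussian variables, and define
\[
\ell(x)=\frac12\,\mathbb E\log\frac{\sum_ic_i^2\xi_i^2}{\sum_i\xi_i^2},\qquad
g_i(c)=\frac{\partial\ell}{\partial x_i}=\mathbb E\,\frac{c_i^2\xi_i^2}{\sum_kc_k^2\xi_k^2}.
\]
The function $\ell$ is convex, and $g(c)$ is a positive probability vector. From $1/a=\frac12\int_0^\infty e^{-sa/2}ds$ we get
\begin{equation}\label{gint}
g_i(c)=\frac12\int_0^\infty\frac{c_i^2}{1+c_i^2s}\prod_k(1+c_k^2s)^{-1/2}\,ds .
\end{equation}

\begin{lemma}\label{identities}
Put $y_i=z_i/\sqrt{c_i}$ and $\Pi=\prod_kc_k$. Then $\Gamma(u_c)$ is diagonal, and
\begin{align}
\MA(u_c)&=\Pi^{-1}\Big(\sum_ic_it_i\Big)e^{-pu_c}\sigma,\label{id1}\\
\Gamma_{ii}(u_c)&=\Pi\,g_i(c)/c_i,\label{id2}\\
m_i(c):=\int\frac{|y_i|^2}{|y|^2}\,\MA(u_c)&=\frac{1-g_i(c)}{p},\label{id3}\\
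pE(u_c)&=\ell(x)-\sum_ix_i .\label{id4}
\end{align}
\end{lemma}

\begin{proof}
The potential $u_c$ is invariant under sign changes, so $\Gamma(u_c)$ is diagonal. In the coordinates $y$ we have $\omega_{u_c}=dd^c\log|y|^2$, and $Q$ is the zero set of $P=\sum c_iy_i^2$. Here $|\nabla P|^2=4\sum c_i|z_i|^2$ and $|\eta_P|^2=\Pi^{-1}|\eta|^2$. Comparing \eqref{vol} with the same formula for $c=(1,\dots,1)$ gives \eqref{id1}.

For \eqref{id2}, push the measure $|z_i|^2e^{-\sum|z_k|^2/c_k}dz$ on $\C^N$ forward by $z\mapsto z\cdot z$. By the coarea formula, its density at $w\in\C$ is
\[
\frac14\int_{\{z\cdot z=w\}}t_i\,e^{-\sum|z_k|^2/c_k}\,d\,\mathrm{vol}_{2N-2}.
\]
This is continuous at $w=0$, since $t_i\le1$ and the fibers have area $O(r^{2N-2})$ in balls of radius $r$. In polar coordinates on the cone, the value at $w=0$ is a dimensional constant times $\Gamma_{ii}(u_c)$. The Fourier transform of the pushed measure is
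\[
\int_{\C^N}|z_i|^2e^{-\sum|z_k|^2/c_k+i\operatorname{Re}(\bar\zeta\,z\cdot z)}dz
=\frac{\pi^N\,\Pi\,c_i}{1+c_i^2|\zeta|^2}\prod_k(1+c_k^2|\zeta|^2)^{-1/2},
\]
which is integrable in $\zeta\in\C$. Fourier inversion and \eqref{gint} give \eqref{id2} up to a dimensional constant. The constant is $1$, as the case $c=(1,\dots,1)$ shows.

For \eqref{id3}, let $|y|=1$. The complex Hessian of $|y_i|^2/|y|^2$ in a direction $v\perp y$ is $|v_i|^2-|y_i|^2|v|^2$. The tangent space of $Q$ is the orthogonal complement of $y$ and of the unit normal $\mathbf n=\overline{\nabla P}/|\nabla P|$. The trace of the Hessian over it is $1-|\mathbf n_i|^2-p|y_i|^2$, and this trace has integral zero against $\MA(u_c)$. Since $|\mathbf n_i|^2=c_it_i/\sum_kc_kt_k$, formulas \eqref{id1} and \eqref{id2} give $\int|\mathbf n_i|^2\MA(u_c)=g_i(c)$. This proves \eqref{id3}.

Finally $\partial E(u_c)/\partial x_i=-m_i(c)$. So the two sides of \eqref{id4} have the same gradient, and both vanish at $x=0$.
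\end{proof}

Formula \eqref{id4} is an instance of the known relation between $E$ and the Chow norm \cite{Zh}. For a positive probability vector $g$ put $\ell^*(g)=\sup_x(g\cdot x-\ell(x))$.

\begin{lemma}\label{ell}
{\rm(i)} We have $\max_ix_i-C_n\le\ell(x)\le\max_ix_i$. Every positive probability vector $g$ equals $g(c)$ for some $c$, and then $\ell^*(g)=g\cdot x-\ell(x)$.

{\rm(ii)} $\ell^*(g)\ge\frac12\sum_ig_i\log(Ng_i)$, with strict inequality unless all $g_i=1/N$.

{\rm(iii)} Unless all $c_i$ are equal,
\begin{equation}\label{product}
\Big(\sum_i\frac{g_i(c)}{c_i}\Big)\Big(\sum_ic_im_i(c)\Big)<1 .
\end{equation}
\end{lemma}

\begin{proof}
(i) The bounds are immediate from the definition. They give
\[
\ell(x)-g\cdot x\ge(\min_ig_i)(\max_ix_i-\min_ix_i)-C_n .
\]
The left side is unchanged when one constant is added to all $x_i$, so it attains its minimum. There $g(c)=g$.

(ii) Take $c_i^2=Ng_i$. By Jensen's inequality $\ell(x)\le\frac12\log(N^{-1}\sum c_i^2)=0$, strictly unless the $c_i$ are equal.

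(iii) Suppose $a=c_i>b=c_j$. By \eqref{gint},
\[
\frac{g_i}{c_i}-\frac{g_j}{c_j}=\frac{a-b}{2}\int_0^\infty
\frac{1-abs}{[(1+a^2s)(1+b^2s)]^{3/2}}\,R(s)\,ds,
\]
where $R(s)=\prod_{k\ne i,j}(1+c_k^2s)^{-1/2}$. With $R$ replaced by $1$ the integral is zero, because the substitution $s\mapsto1/(a^2b^2s)$ changes its sign. Since $N\ge3$, $R$ is strictly decreasing, and $1-abs$ passes from positive to negative values. So the integral is positive.

Hence both $g_i/c_i$ and $g_i$ are ordered in the same way as $c_i$. Chebyshev's sum inequality gives
\[
\Big(\sum c_i\Big)\Big(\sum\frac{g_i}{c_i}\Big)<N,\qquad \sum c_ig_i\ge\frac1N\sum c_i .
\]
By \eqref{id3} and $p=N-1$, the second inequality implies $\sum c_im_i\le N^{-1}\sum c_i$. Together with the first, this is \eqref{product}.
\end{proof}

\section{Proof of Theorems \ref{main2} and \ref{Szego}}

A smooth path $u_s$, $0\le s\le1$, in $\HH$ is a \emph{subgeodesic} if $\ddot u-|\partial\dot u|^2_{\omega_u}\ge0$. Equivalently, $\omega+dd^cU\ge0$ for $U(\zeta,z)=u_{\operatorname{Re}\zeta}(z)$. Convex combinations of subgeodesics are subgeodesics. We use three known results.

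\smallskip
\noindent\emph{Chen} \cite{Chen}. For every $\varepsilon>0$, any two points of $\HH$ are joined by a smooth path in $\HH$ with $(\ddot u-|\partial\dot u|_{\omega_u}^2)\MA(u)=\varepsilon\sigma$. Along such a path $\frac{d^2}{ds^2}E(u_s)=\varepsilon$.

\smallskip
\noindent\emph{Berndtsson} \cite[Theorem 1.2]{B09}. If $v_s$ is a subgeodesic, then the trivial bundle with fiber $H^0(Q,K_Q\otimes\mathcal O(p))$ over the strip $0<\operatorname{Re}\zeta<1$, with the metric $\Gamma(v_{\operatorname{Re}\zeta})$, has semipositive curvature.

\smallskip
\noindent\emph{Berman} \cite[Corollary 2]{Ber09}. For $v\in\HH$,
\begin{equation}\label{berman}
\frac1N\log\det(N\Gamma(v))\le-pE(v),
\end{equation}
with equality if and only if $\omega_v=A^*\omega$ for some $A\in\GG$. We need only the equality case.

\smallskip
Fix a positive probability vector $g$. Number the coordinates so that $g_1\ge\dots\ge g_N$, and put $g_{N+1}=0$. Let $[M]_j$ denote the upper left $j\times j$ block of a matrix $M$, and define
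\[
\LL_g(v)=\sum_{j=1}^N(g_j-g_{j+1})\log\det[\Gamma(v)^{-1}]_j .
\]
The $j$-th determinant is the squared norm of a constant section of the $j$-th exterior power of the dual of Berndtsson's bundle. That exterior power is Griffiths seminegative, so the logarithm of the norm is subharmonic. Hence $\LL_g$ is convex along subgeodesics.

At a point $v$ where $\Gamma(v)$ is diagonal, we have
\begin{equation}\label{diag}
\LL_g(v)=-\sum_ig_i\log\Gamma_{ii}(v),\qquad d\LL_g(v)=p\,\nu_g(v),
\end{equation}
where $\nu_g(v)$ is the probability measure
\[
\nu_g(v)=\sum_i\frac{g_it_i}{\Gamma_{ii}(v)}\,e^{-pv}\sigma .
\]

\begin{proposition}\label{convex}
Let $0<\beta\le p$ and $D(u)=\LL_g(\beta u/p)-\beta E(u)$. Suppose that $u_0\in\HH$ satisfies
\begin{equation}\label{crit}
\Gamma(\beta u_0/p)\text{ is diagonal},\qquad \nu_g(\beta u_0/p)=\MA(u_0).
\end{equation}
Then $u_0$ minimizes $D$ on $\HH$. If $\beta<p$, all potentials satisfying \eqref{crit} have the same Monge--Amp\`ere measure.
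\end{proposition}

\begin{proof}
Put $\tau=p-\beta$. Join $u_0$ to $u_1\in\HH$ by Chen's path $u_s$, and let $\chi_s$ be any subgeodesic with $\chi_0=0$. The function
\[
h(s)=\LL_g\big((\beta u_s+\tau\chi_s)/p\big)-\beta E(u_s)
\]
satisfies $h''\ge-\beta\varepsilon$. By \eqref{diag} and \eqref{crit}, $h'(0)=\tau\int\dot\chi_0\,\MA(u_0)$. The values $h(0)$, $h'(0)$ and $h(1)$ do not depend on $\varepsilon$. Letting $\varepsilon\to0$, we get
\begin{equation}\label{tangent}
\LL_g\big((\beta u_1+\tau\chi_1)/p\big)-\beta E(u_1)\ge D(u_0)+\tau\int\dot\chi_0\,\MA(u_0).
\end{equation}
The choice $\chi_s=0$ proves the first assertion.

Now let $\tau>0$ and suppose that $u_1$ also satisfies \eqref{crit}. Then $D(u_1)=D(u_0)$. Given $f\in C^\infty(Q)$, there is a $C$ such that $\chi_s=\delta sf+C\delta^2s^2$ is a subgeodesic for all small $|\delta|$. By \eqref{diag}, the left side of \eqref{tangent} is $D(u_1)+\tau\delta\int f\,\MA(u_1)+O(\delta^2)$. Hence
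\[
\tau\delta\int f\,\big(\MA(u_1)-\MA(u_0)\big)\ge-O(\delta^2)
\]
for both signs of $\delta$. So $\MA(u_1)=\MA(u_0)$.
\end{proof}

That a strictly positive twisting form gives uniqueness is familiar from the K\"ahler--Einstein setting \cite{BM,B15}. The following is our key estimate.

\begin{proposition}\label{keyprop}
If $v\in\HH$ and $\Gamma(v)$ is diagonal, then for every positive probability vector $g$,
\begin{equation}\label{key}
\sum_ig_i\log\frac{\Gamma_{ii}(v)}{g_i}+\ell^*(g)\le-pE(v).
\end{equation}
\end{proposition}

\begin{proof}
Choose $c$ with $g(c)=g$. By \eqref{id1} and \eqref{id2}, $\nu_g(u_c)=\MA(u_c)$. So $u_c$ minimizes $\LL_g-pE$, by Proposition \ref{convex} with $\beta=p$. By \eqref{id2} and \eqref{id4}, the minimum is
\begin{equation}\label{value}
\LL_g(u_c)-pE(u_c)=-\sum_ig_i\log g_i+g\cdot x-\ell(x)=-\sum_ig_i\log g_i+\ell^*(g).
\end{equation}
Now evaluate $\LL_g-pE$ at $v$ using \eqref{diag}.
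\end{proof}

\begin{proof}[Proof of Theorem \ref{Szego}]
The double integral equals $\tr(\Gamma\Gamma^T)$ with $\Gamma=\Gamma(u)$. By \eqref{action} and $A^TA=\mathrm{Id}$, both sides of the inequality are $\GG$-invariant. As for the two-point functional in \cite{GHX}, we may therefore assume that the measure is centered. By Lemma \ref{KN}(ii) we may even take $\Gamma$ diagonal.

Apply \eqref{key} with $g_i=\Gamma_{ii}^2/\sum_k\Gamma_{kk}^2$. By Lemma \ref{ell}(ii),
\[
-pE(u)\ge\frac12\sum_ig_i\log\frac{N\Gamma_{ii}^2}{g_i}=\frac12\log\Big(N\sum_k\Gamma_{kk}^2\Big).
\]
This is the desired inequality. If equality holds, then $g$ is uniform by Lemma \ref{ell}(ii). So $\Gamma$ is scalar and equality holds in \eqref{berman}, which gives $\omega_u=A^*\omega$. Conversely, equality holds for constants, and hence on their $\GG$-orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(a) Let $v=\beta u/p\in\HH$. The matrix $\Gamma=\Gamma(v)$ is real and symmetric. The Cauchy--Schwarz inequality, Theorem \ref{Szego} and the concavity of $E$ give
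\[
\int e^{-\beta u}d\sigma=\tr\Gamma\le\big(N\tr(\Gamma\Gamma^T)\big)^{1/2}\le e^{-pE(v)}\le e^{-\beta E(u)} .
\]
In case of equality, $\Gamma$ is scalar and $v=A\cdot0+\text{const}$. By \eqref{action}, $A$ is then unitary, so $u$ is constant.

(b) Let $\mu=\MA(u)$ be centered. Choose $A$ such that $\Gamma(A\cdot u)$ is diagonal. Part (a) for $A\cdot u$, formula \eqref{action} and Jensen's inequality give
\[
-pE(u)\ge\log\int\frac{|A^{-1}z|^2}{|z|^2}e^{-pu}d\sigma
\ge\int\log\frac{|A^{-1}z|^2}{|z|^2}\,d\mu-p\int u\,d\mu-\Ent(\mu).
\]
The first term on the right is nonnegative by Lemma \ref{KN}(i), which proves (b). In case of equality, $A\in SO(N)$ and $A\cdot u$ is constant, so $u$ is constant.

It remains to prove optimality. Take $c=(\varepsilon,1,\dots,1)$ and let $\varepsilon\to0$. The measures $\MA(u_c)$ and $e^{-\beta u_c}\sigma$ are centered, by symmetry. By \eqref{id1}, \eqref{id4} and Lemma \ref{ell}(i),
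\begin{equation}\label{bounded}
\Ent(\MA(u_c))-p(I-J)(u_c)=\int\log\Big(\sum c_it_i\Big)\MA(u_c)-\ell(x)\le C_n .
\end{equation}
On the other hand, $u_c\ge\log(t_1/\varepsilon)$ and $pE(u_c)=\log(1/\varepsilon)+O(1)$. So $J(u_c)\to\infty$, and therefore $(I-J)(u_c)\to\infty$. Thus (b) fails for any coefficient larger than $p$. By Jensen's inequality,
\[
\log\int e^{-\beta u_c}d\sigma+\beta E(u_c)\ge\beta(I-J)(u_c)-\Ent(\MA(u_c)),
\]
so (a) fails for $\beta>p$ as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A change of variables gives
\[
(I-J)(A\cdot u)=(I-J)(u)+\int\log\frac{|A^{-1}z|^2}{|z|^2}\,\MA(u).
\]
By Lemma \ref{KN}, every orbit contains a potential with centered Monge--Amp\`ere measure, and $(I-J)^{\GG}$ is attained there. The K-energy is $\GG$-invariant because the Futaki invariant of $Q$ vanishes. So Theorem \ref{main2}(b) gives $\mathcal M\ge(I-J)^{\GG}$. By \eqref{bounded}, the coefficient $1$ cannot be increased.
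\end{proof}

\section{The Classification Result}

We now prove Theorem \ref{main1}. Let $u$ solve \eqref{eq} with $n<\beta\le p$, and put $\tau=p-\beta$. Add a constant to $u$ so that
\[
\mu:=\MA(u)=e^{-\beta u}\sigma .
\]
By Lemma \ref{KW} and a rotation, we may assume that $G(\mu)=\operatorname{diag}(g)$ for a positive probability vector $g$. Choose $c$ with $g(c)=g$. We shall compare $u$ with $u_c$ and conclude that all $c_i$ are equal.

\smallskip
\noindent\emph{Step 1: an upper bound for $-E(u)$.}
We have $\Gamma(\beta u/p)=\operatorname{diag}(g)$ and $\nu_g(\beta u/p)=\mu$. Thus $u$ satisfies \eqref{crit}, and Proposition \ref{convex} gives
\[
-\sum_ig_i\log g_i-\beta E(u)\le\LL_g(\beta u_c/p)-\beta E(u_c).
\]
The matrix $\Gamma(\beta u_c/p)$ is diagonal, with entries $\int e^{\tau u_c}t_ie^{-pu_c}d\sigma$. Apply Jensen's inequality to each entry and use $\nu_g(u_c)=\MA(u_c)$. This yields
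\[
\LL_g(\beta u_c/p)\le\LL_g(u_c)-\tau\int u_c\,\MA(u_c).
\]
With \eqref{value} we obtain
\begin{equation}\label{upper}
-\beta E(u)\le\ell^*(g)+\tau\Big(E(u_c)-\int u_c\,\MA(u_c)\Big).
\end{equation}

\smallskip
\noindent\emph{Step 2: the case $\beta=p$.}
Apply \eqref{key} to $u$ with the probability vector $g_i'=c_ig_i/\sum_kc_kg_k$. Since $\ell^*(g')\ge g'\cdot x-\ell(x)$, we get
\[
\log\sum_ic_ig_i-\ell(x)\le-pE(u).
\]
By \eqref{upper}, the right side is at most $g\cdot x-\ell(x)$. So $\log\sum g_ic_i\le\sum g_i\log c_i$, which forces all $c_i$ to be equal. Then $\ell^*(g)=0$, and \eqref{upper} reads
\[
-pE(u)\le0=\log\int e^{-pu}d\sigma .
\]
Hence equality holds in Theorem \ref{main2}(a), and $u$ is constant.

\smallskip
\noindent\emph{Step 3: the case $\beta<p$.}
If $R$ is a sign change, then $u\circ R$ satisfies \eqref{crit} with the same $g$. By the second part of Proposition \ref{convex}, $\mu$ is invariant under all sign changes.

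Let $v=(\beta u+\tau u_c)/p\in\HH$. Then $\Gamma(v)=G(e^{-\tau u_c}\mu)$ is diagonal. Since $t_i\mu/g_i$ is a probability measure and $\sum t_i=1$, Jensen's inequality gives
\[
\sum_ig_i\log\frac{\Gamma_{ii}(v)}{g_i}\ge-\tau\int u_c\,d\mu .
\]
Moreover $pE(v)\ge\beta E(u)+\tau E(u_c)$ by concavity. So \eqref{key} implies
\begin{equation}\label{lower}
-\beta E(u)\ge\ell^*(g)+\tau\Big(E(u_c)-\int u_c\,d\mu\Big).
\end{equation}
Since $\tau>0$, \eqref{upper} and \eqref{lower} give $\int u_c\,\MA(u_c)\le\int u_c\,d\mu$.

We now use the two expressions
\[
u_c=\log\sum_i\frac{t_i}{c_i}=-\log\sum_ic_i\frac{|y_i|^2}{|y|^2}
\]
and apply Jensen's inequality on each side:
\[
-\log\sum_ic_im_i(c)\le\int u_c\,\MA(u_c)\le\int u_c\,d\mu\le\log\sum_i\frac{g_i}{c_i}.
\]
This contradicts \eqref{product} unless all $c_i$ are equal. Hence $g$ is uniform. For uniform $g$ the zero potential also satisfies \eqref{crit}, so $\mu=\sigma$ by Proposition \ref{convex}. Therefore $u$ is constant, and Theorem \ref{main1} is proved. \qed

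\section{Existence of Nonconstant Solutions}

In this section we prove Theorem \ref{main3} by shooting. Fix $\beta\in(n+1,n+2)$. The letters $x$ and $P$ now denote functions of one variable.

In the chart $z_N=\sqrt{-1}$, write $z'=(z_1,\dots,z_{n+1})$. Then $z'\cdot z'=1$ and $|z'|^2=\cosh r$ with $r\ge0$. Put $x=\tanh(r/2)$. The function $x^2=1-2t_N$ is smooth on $Q$. For $u=u(r)$ we have $\omega_u=dd^c\psi$ with $\psi=\log(1+\cosh r)+u$, and we set
\[
P=\psi_r=x+u_r .
\]
Consider the point $z'=(\cosh\frac r2,\sqrt{-1}\sinh\frac r2,0,\dots,0)$. There the complex Hessian of $\psi$ is diagonal, with one entry $P_r$ and $n-1$ entries $P/\sinh r$, in a frame independent of $\psi$ (compare \cite{St}). Hence
\[
\frac{\MA(u)}{\sigma}=\frac{(P^n)_r}{(x^n)_r}.
\]

For $a>0$ we therefore solve
\begin{equation}\label{ivp}
u(0)=0,\qquad u_r=P-x,\qquad P^n=a\int_0^re^{-\beta u}\,d(x^n).
\end{equation}
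In the variable $x$ this is the Volterra equation
\[
u_x=\frac{2x}{1-x^2}\Big[\Big(a\int_0^1e^{-\beta u(sx)}d(s^n)\Big)^{1/n}-1\Big].
\]
Picard iteration gives a unique local solution, analytic in $x^2$ and $a$. It extends to all $r\ge0$, because $u\ge-r$ bounds $P$ on bounded intervals. For $a=1$ the solution is $u=0$, $P=x$.

Put $M(a)=\lim_{r\to\infty}P(r)$ and $f=(P^n)_r>0$. Differentiation gives
\begin{equation}\label{fode}
\frac{f_r}{f}=\frac{n-1}{\sinh r}+(\beta-1)x-\beta P .
\end{equation}

\begin{lemma}
There is an $a\in(0,1)$ with $M(a)=1$.
\end{lemma}

\begin{proof}
Suppose $P\le(\beta-1)/\beta$ for all $r$. Since $1-x$ is integrable, \eqref{fode} would bound $f$ away from zero at infinity, and $P$ would be unbounded. So $P$ exceeds $(\beta-1)/\beta$ at some finite $r$. Then \eqref{fode} shows that $f$ decays exponentially, locally uniformly in $a$. Thus $M$ is finite and continuous, and $M>(\beta-1)/\beta$.

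Multiply \eqref{fode} by $f$ and integrate over $(0,\infty)$. For every $R>0$ this gives
\[
\frac{\beta n}{n+1}M^{n+1}\ge(\beta-1)\int_0^\infty xf\,dr\ge(\beta-1)\,x(R)\big(M^n-P(R)^n\big).
\]
We have $P(R)^n\le ae^{\beta R}$. Letting $a\to0$ and then $R\to\infty$, we find
\[
\liminf_{a\to0}M(a)\ge\frac{(\beta-1)(n+1)}{\beta n}>1,
\]
where the last inequality is equivalent to $\beta>n+1$.

Since $M(1)=1$, it remains to show that $M'(1)>0$. The function $w=\partial_au$ satisfies
\[
nP^{n-1}w_r=\int_0^r(a^{-1}-\beta w)f\,dr .
\]
Gronwall's inequality and the decay of $f$ give $|w|\le C(1+r)$, uniformly for $a$ near $1$. We may therefore differentiate $M^n=\int f\,dr$ under the integral sign. At $a=1$ the function $v=1-\beta w$ satisfies
\[
\big(x^{n-1}(1-x^2)v_x\big)_x=-2\beta x^{n-1}v,\qquad v(0)=1,
\]
and $nM'(1)=\int_0^1v\,d(x^n)$. Hence $v={}_2F_1(b_+,b_-;\frac n2;x^2)$, where $b_++b_-=\frac n2$ and $b_+b_-=-\frac\beta2$. As $0<\beta<n+2$, we have $-1<b_-<0<b_+$. Termwise integration and Gauss's formula, with $\mathbf\Gamma$ denoting Euler's function, give
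\[
nM'(1)={}_2F_1\Big(b_+,b_-;\frac n2+1;1\Big)=\frac{\mathbf\Gamma(\frac n2+1)}{\mathbf\Gamma(1+b_+)\,\mathbf\Gamma(1+b_-)}>0 .
\]
So $M(a)<1$ for $a$ slightly less than $1$, and the intermediate value theorem applies.
\end{proof}

Take this value of $a$. Both $1-P$ and $1-x$ decay exponentially, so $u$ extends continuously to $x=1$. Near $x=1$ we have
\[
1-P^n=a\int_x^1e^{-\beta u(s)}d(s^n),\qquad u_x=\frac2{1+x}\Big(1-\frac{1-P}{1-x}\Big).
\]
If $u$ is $C^k$ up to $x=1$, these formulas show that it is $C^{k+1}$. Thus $u$ is a smooth function of $x^2\in[0,1]$, hence a smooth $O(n+1)$-invariant function on $Q$. It satisfies $\omega_u^n=ae^{-\beta u}\omega^n$. The form $\omega_u$ is nowhere degenerate and is positive at a minimum point of $u$, so $u\in\HH$. Finally, $u$ is nonconstant because $u(0)=0$ and $a\ne1$. This proves Theorem \ref{main3}. \qed

\section{Discussion}

For $n=1$, every smooth solution of \eqref{S2} automatically corresponds to a potential in $\HH$. Theorem \ref{main1} is then exactly the uniqueness theorem of \cite{GM} for $\frac12\le\alpha<1$. The proof above uses neither an isoperimetric inequality nor a reduction to axial symmetry. It views the sphere as a plane conic and compares a solution with the metrics induced by Hermitian forms on $\C^3$.

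The quadric enters through \eqref{id1}. Its Gauss map is linear. Consequently the Hermitian forms that define the metrics $u_c$ and those that weight the right side of \eqref{id1} are defined on spaces of the same dimension, and every weight vector $g$ occurs. Proposition \ref{convex} has an analogue on other Fano manifolds, but we have no substitute there for the family $u_c$. We make no claim about the other compact Hermitian symmetric spaces, and we do not classify the solutions on $Q^n$ for $\beta>n+1$.

\end{document}
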